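\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\RT}{\mathsf{RT}}
\newcommand{\GRT}{\mathsf{GRT}}
\newcommand{\FS}{\mathsf{FS}}
\newcommand{\RCA}{\mathsf{RCA}_0}
\newcommand{\WKL}{\mathsf{WKL}_0}
\newcommand{\ACA}{\mathsf{ACA}_0}
\newcommand{\PRA}{\mathsf{PRA}}
\newcommand{\IS}{\mathsf{I}\Sigma}
\newcommand{\BS}{\mathsf{B}\Sigma}
\newcommand{\Tsf}{\mathsf{T}}
\newcommand{\Sub}[1]{#1\mbox{-}\mathsf{Subset}}
\newcommand{\Cod}{\operatorname{Cod}}

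\title{Graded colorings and a finitistic dichotomy\\ for Ramsey-like theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine which Ramsey-like theorems are finitistically reducible, for every size of tuples and every fixed number of colors. A statement given by finitely many forbidden patterns either implies $\Sigma^0_2$ induction or is $\forall\Pi^0_3$-conservative over $\RCA$, and a finite test on the patterns tells which. For the thin set theorems, the dividing line is given by the Fubini numbers $1,1,3,13,75,\dots$. The conservation theorem also covers the free set theorem in every dimension and the pigeonhole principle for all arithmetical sets. In particular, no level of the pigeonhole hierarchy implies $\Sigma^0_2$ induction, which answers a question of Le Hou\'erou, Levy Patey and Mimouni.
\end{abstract}

\section{Introduction}

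The strength of a partition theorem depends on the size of the tuples, on the number of colors, and on the complexity of the coloring. The role of each parameter depends in turn on how strength is measured.

One measure counts applications. Building on work of Liu~\cite{liu}, Cervelle, Gaudelier and Levy Patey~\cite{cgp} showed that no finite product of instances of Ramsey's theorem for two colors can replace one instance with three colors under computable reduction. Their argument rests on the pigeonhole principle for sets which are only $\Delta^0_2$.

A second measure, central to reverse mathematics, allows any number of applications and asks which facts of arithmetic become provable. A theory is \emph{finitistically reducible} if each of its $\Pi^0_2$ theorems is provable in primitive recursive arithmetic ($\PRA$). This is the case of $\RCA$ and $\WKL$, see Simpson~\cite{simpson}. It is not the case of $\Sigma^0_2$ induction ($\IS^0_2$), which proves the totality of the Ackermann function. In this article, we study the effect of the three parameters on this second measure.

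\subsection{Ramsey's theorem}

Let $\RT^n_k$ state that every coloring $f:[\NN]^n\to k$ is constant on $[H]^n$ for some infinite set $H$. Let $k\geq2$. For $n\geq 3$, this statement is equivalent to $\ACA$ by Jockusch~\cite{jockusch} and Simpson~\cite{simpson}. For $n=2$, Cholak, Jockusch and Slaman~\cite{cjs} proved that it is $\Pi^1_1$-conservative over $\RCA+\IS^0_2$, and Chong, Slaman and Yang~\cite{csy} proved that it does not imply $\IS^0_2$. Patey and Yokoyama~\cite{py} then showed that $\WKL+\RT^2_2$ is $\forall\Pi^0_3$-conservative over $\RCA$, hence finitistically reducible.

Their theorem has since been refined. The underlying finite bounds were studied in \cite{ky,lp}. Over $\Sigma^0_2$ bounding ($\BS^0_2$), $\Pi^0_4$-conservation was obtained in \cite{lpy}, and $\Pi^1_1$-conservation has been announced (see the references of \cite{ovw}). These results are about colorings of pairs.

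Beyond pairs, there are two standard ways of staying below $\ACA$. The first is to ask less of the solution. The \emph{thin set theorem} $\RT^n_{k,\ell}$ asks for an infinite set on which $f$ takes at most $\ell$ values. The \emph{free set theorem} $\FS^n$ asks, given $f:[\NN]^n\to\NN$, for an infinite set $H$ with $f(s)\notin H\setminus s$ for all $s\in[H]^n$, see~\cite{cghj}. Wang~\cite{wang} proved that $\FS^n$ does not imply $\ACA$. Cholak and Patey~\cite{cp} proved that $\RT^n_{k,\ell}$ does not imply $\ACA$ when $\ell$ is at least the Catalan number $C_{n-1}$. When the number of colors is unbounded, the thin set theorem implies bounding principles, by Miyata and Yokoyama~\cite{my}.

The second way is to color singletons with a coloring of high complexity. The scheme $\Sub{\Sigma^0_m}$ states, for each $\Sigma^0_m$ formula $\varphi(x)$ with parameters, that $\varphi$ has a constant truth value on some infinite set. Le Hou\'erou, Levy Patey and Mimouni~\cite{lpm} proved that these schemes form a strict hierarchy, and that $\Sub{\Sigma^0_m}$ is $\Pi^1_1$-conservative over $\RCA+\IS^0_m$ for $m\geq2$. They left open whether any of them implies $\IS^0_2$.

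\subsection{Ramsey-like theorems}

Patey~\cite{like} introduced a common form for statements of the first kind. A \emph{pattern} is a coloring $\pi:[m]^n\to k$ with $m\geq n$. A set $H$ \emph{avoids} $\pi$ for $f$ if there are no $x_0<\dots<x_{m-1}$ in $H$ such that $f(\{x_i:i\in E\})=\pi(E)$ for all $E\in[m]^n$. For a finite set $\W$ of patterns, the \emph{Ramsey-like theorem} $\RT^n_k(\W)$ states that for each $f:[\NN]^n\to k$, some infinite set avoids all members of~$\W$.

\begin{question}\label{q:main}
Which Ramsey-like theorems are finitistically reducible?
\end{question}

The answer uses the following notion.

\begin{definition}
A \emph{grading} of a set $H\subseteq\NN$ is a function $\lambda:[H]^2\to\NN$ such that
\[\lambda(x,z)=\max\{\lambda(x,y),\lambda(y,z)\}\quad\text{whenever }x<y<z.\]
The \emph{profile} of $\{x_1<\dots<x_n\}\subseteq H$ is $(\lambda(x_1,x_2),\dots,\lambda(x_{n-1},x_n))$. Its \emph{shape} is the relative order of the entries of the profile, ties included. A coloring of $[H]^n$ is \emph{graded by $\lambda$} if sets of the same shape have the same color. It is \emph{graded} if this holds for some grading of $H$.
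\end{definition}

The number of possible shapes of $n$-element sets is the number $F_{n-1}$ of weak orders on $n-1$ objects. These are the Fubini numbers $F_0=F_1=1$, $F_2=3$, $F_3=13$, $F_4=75$, and so on. For instance, a triple has one of three shapes, according to whether its first gap is lower than, equal to, or higher than its second gap.

Let $\GRT^n_k$ state that every $f:[\NN]^n\to k$ is graded on some infinite set. Let $\Tsf$ be the theory made of $\WKL$ and of the statements
\[\GRT^n_k,\qquad \FS^n,\qquad \Sub{\Sigma^0_m}\qquad\text{for all standard }n,k,m\geq1.\]

\begin{theorem}\label{thm:conservation}
$\Tsf$ is $\forall\Pi^0_3$-conservative over $\RCA$. In particular, it is finitistically reducible and does not prove $\IS^0_2$.
\end{theorem}

Since $\GRT^2_k$ is $\RT^2_k$, this contains the theorem of Patey and Yokoyama, which our proof does not use. It also answers the question from \cite{lpm} negatively, for all levels of the hierarchy together. Our second theorem answers Question~\ref{q:main}.

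\begin{theorem}\label{thm:dichotomy}
Let $n,k\geq1$ and let $\W$ be a finite set of patterns.
\begin{enumerate}[label=(\alph*)]
\item If no member of $\W$ is graded, then $\Tsf$ proves $\RT^n_k(\W)$.
\item If some member of $\W$ is graded, then $\RCA+\RT^n_k(\W)$ proves $\IS^0_2$.
\end{enumerate}
\end{theorem}

Only the relative order of the values of a grading matters, so one can decide which case holds. For thin sets, the test takes a numerical form.

\begin{corollary}\label{cor:thin}
Let $n\geq1$ and $1\leq\ell<k$. If $\ell\geq F_{n-1}$, then $\WKL+\RT^n_{k,\ell}$ is $\forall\Pi^0_3$-conservative over $\RCA$. If $\ell<F_{n-1}$, then $\RCA+\RT^n_{k,\ell}$ proves $\IS^0_2$.
\end{corollary}

This threshold is different from the one for cone avoidance.
\[
\begin{array}{l|ccccc}
n&2&3&4&5&6\\\hline
C_{n-1}\ \text{(cone avoidance \cite{cp})}&1&2&5&14&42\\
F_{n-1}\ \text{(finitistic reducibility)}&1&3&13&75&541
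\end{array}
\]
Thus for each $n\geq3$, there are thin set theorems with a fixed number of colors which are weaker than $\ACA$ and yet prove $\IS^0_2$. The simplest one says that every $3$-coloring of triples omits a color on some infinite set.

\subsection{Definitions and notation}

We refer to Simpson~\cite{simpson} for reverse mathematics and to H\'ajek and Pudl\'ak~\cite{hp} for models of arithmetic. A $\forall\Pi^0_3$ sentence has the form $\forall X\,\varphi(X)$, with $\varphi$ a $\Pi^0_3$ formula. We write $[X]^{\leq n}$ for the collection of subsets of $X$ of size at most $n$. For a tuple $\bar y$, the notation $\bar y\leq q$ means that all its entries are at most $q$.

Throughout Sections~\ref{sec:framework} and~\ref{sec:conservation}, $M$ is a nonstandard model of $\IS_1$. There, sets, trees and colorings are finite objects of $M$ unless stated otherwise, and primitive recursive functions have standard definitions. We use the finite Ramsey theorem only for standard exponents. It holds in $M$ with primitive recursive bounds.

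A \emph{cut} is a nonempty proper initial segment $I$ of $M$ closed under successor. It is \emph{semiregular} if $E\cap I$ is bounded in $I$ for every $M$-finite set $E$ with $|E|\in I$. We let $\Cod(M/I)$ be the collection of all sets $E\cap I$ with $E$ an $M$-finite set. We rely on the following classical fact.

\begin{proposition}[{Kirby and Paris~\cite{kp}, see \cite[Section IX.3]{simpson}}]\label{prop:kp}
If $I$ is a semiregular cut of $M$, then $I$ is closed under addition and multiplication, and $(I,\Cod(M/I))\models\WKL$.
\end{proposition}

\subsection{Organization of the paper}

Section~\ref{sec:ideas} outlines the arguments and their sources. Section~\ref{sec:framework} proves a Ramsey theorem for finite trees. Section~\ref{sec:conservation} extends it to arithmetical colorings and proves Theorem~\ref{thm:conservation}. Section~\ref{sec:induction} gives the lower bound, and deduces Theorem~\ref{thm:dichotomy} and Corollary~\ref{cor:thin}.

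\section{Core ideas}\label{sec:ideas}

\subsection{Conservation}

We follow the indicator method of Kirby and Paris~\cite{kp}, as applied to Ramsey's theorem by Bovykin and Weiermann~\cite{bw} and by Patey and Yokoyama~\cite{py}. One starts with a very large finite set in a nonstandard model, shrinks it once for each instance, and takes a cut lying inside all the resulting sets. Largeness is measured by the height of a tree, in the spirit of the $\omega^a$-large sets of Ketonen and Solovay~\cite{ks}. What has to be shown is that the height lost at each step can be bounded independently of the size of the leaves.

For homogeneous sets of triples there is no such bound. We show that the only obstruction comes from the tree itself: after thinning, the color of a tuple depends only on the order of the heights at which its elements separate. The proof processes the children of a node from right to left, as in the grouping arguments of \cite{py,ky}. Tree shapes also appear in the analysis of cone avoidance in \cite{cp,like}. The difference here is that a tree of bounded height forces ties, and allows heights in different branches to be compared. This is why Fubini numbers replace Catalan numbers.

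\subsection{Arithmetical colorings}

An arithmetical formula does not define a coloring in the ambient model, since its quantifiers range over a cut which is not yet built. However, this cut will be approached by the nodes along one branch of the tree. We record the behavior of the formula with respect to the bounds given by a branch, in the manner of Ehrenfeucht--Fra\"{\i}ss\'e types. The number of possible records depends on the height of the tree, and not on the size of the bounds. The records can therefore be used as colors.

\subsection{Induction}

Coloring a tuple by comparing consecutive gaps goes back to the stepping-up construction of Erd\H{o}s, Hajnal and Rado~\cite{ehr}. A failure of $\IS^0_2$ provides a bounded function with no limit superior, and hence a grading of $\NN$. We show that every infinite set contains every shape for this grading.

\section{General framework}\label{sec:framework}

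\subsection{Trees}

\begin{definition}
A \emph{tree of height $a$ over $p$} is a nonempty set $T$ of numbers greater than $p$, together with partitions $P_0,\dots,P_a$ of $T$ into intervals of $T$, such that $P_0$ consists of singletons, $P_a=\{T\}$, and each $P_j$ refines $P_{j+1}$. The members of $P_j$ are the \emph{nodes of height $j$}. The \emph{children} of a node of height $j+1$ are the nodes of height $j$ which it contains. The \emph{base} $b(B)$ of a node $B$ is the greatest element of $T$ below $B$, or $p$ if there is none.

Given a function $W$, we call $T$ a \emph{$W$-tree} if every node $B$ of positive height has at least $W(b(B))$ children. We call $T$ \emph{large} if every such node has at least $b(B)+2$ children, and \emph{basic} if it has exactly $b(B)+2$ children.
\end{definition}

A node $B$ is itself a tree over $b(B)$. A nonempty subset of $T$ with the induced partitions is a \emph{subtree}. When passing to a subtree, bases can only decrease. Every tree carries the grading $\lambda_T$, where $\lambda_T(x,y)$ is the least height of a node containing $x$ and $y$. Profiles and shapes in $T$ refer to this grading.

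\begin{lemma}\label{lem:basic}
Let $T$ be a tree of standard height $a$ over $p$.
\begin{enumerate}[label=(\alph*)]
\item If all nodes of positive height have at least $t$ children, with $t\geq1$ standard, then every sequence in $\{1,\dots,a\}^{t-1}$ is the profile of a subset of $T$.
\item If $T$ is large and $1\leq j_1<\dots<j_r\leq a$, then $T$ contains a basic tree $T'$ of height $r$ over $p$ whose nodes of height $i\geq1$ are the nonempty sets $B\cap T'$, for $B$ a node of $T$ of height $j_i$. Moreover $\lambda_T(x,y)=j_{\lambda_{T'}(x,y)}$ on $T'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), cut the sequence at its entries equal to $a$. There are at most $t$ pieces. By induction on $a$, realize them in successive children of the root.

For (b), keep only the first child of each node whose height is not among the $j_i$, and forget the corresponding partitions. This gives a large tree of height $r$. Now any large tree over $q$ has a basic subtree over any $q'\leq q$. Indeed, keep the first $q'+2$ children of the root. By induction on the height, replace them from left to right by basic subtrees, the first one over $q'$ and each of the others over the maximum of the previous replacement.
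\end{proof}

The next lemma exchanges height for branching.

\begin{lemma}\label{lem:widen}
For every standard $a$ and every primitive recursive function $W$, there is a standard $e$ such that every basic tree over $p$ of height at least $ae$ contains a $W$-tree of height $a$ over $p$.
\end{lemma}
\begin{proof}
Let $G_0(q)=q+1$, and let $G_{e+1}(q)$ be obtained by applying $G_e$ to $q$ exactly $q+2$ times. This is a version of the Ackermann hierarchy, so there is a standard $e\geq1$ such that $\IS_1$ proves $W(q)+q\leq G_e(q)$ for all $q$.

We claim that for standard $d$, a node of height $h\geq d$ and base at least $q$ contains at least $G_d(q)-q$ nodes of height $h-d$. This is clear for $d=0$. Assume it for $d$, and let $C_1<C_2<\cdots$ be the children of a node of height $h\geq d+1$ and base at least $q$. Set $q_0=q$ and $q_{i+1}=G_d(q_i)$. Suppose that the first $i$ children contain at least $q_i-q$ nodes of height $h-d-1$. These nodes are disjoint and lie above $q$, so $b(C_{i+1})\geq q_i$. Hence $C_{i+1}$ contains at least $q_{i+1}-q_i$ further such nodes. Taking $i=q+2$ gives the claim.

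Now take the first node of height $ae$, and keep only the partitions $P_0,P_e,\dots,P_{ae}$. By the claim, this is a $W$-tree over $p$.
\end{proof}

\subsection{Canonical subtrees}

The following lemma is the combinatorial core of the article. It loses branching but no height. The parameters $u$ are needed for the induction, and will be used again in Section~\ref{sec:arith}.

\begin{lemma}\label{lem:canon}
For all standard $n\geq1$ and $a$, there is a primitive recursive function $W$ with the following property. Let $T$ be a $W$-tree of height $a$ over $p\geq2$, and let $f$ color the subsets of $\{0,\dots,\max T\}$ of size at most $n$ with at most $p$ colors. Then $T$ has a large subtree $T'$ such that
\begin{equation}\label{eq:canon}
f(u\cup s)=f(u\cup s')
\end{equation}
whenever $B$ is a node of $T'$, $u\subseteq\{0,\dots,b(B)\}$, and $s,s'\subseteq B$ are nonempty sets with the same profile and $|u|+|s|\leq n$.
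\end{lemma}
\begin{proof}
We use an external induction on $a$. There is nothing to prove for $a=0$. Let $W_0$ work for $a$.

\medskip
\emph{Choice of $W$.} Let $D$ be the number of lists of at most $n$ sequences over $\{1,\dots,a\}$, each of length less than $n$. By the finite Ramsey theorem, there is a primitive recursive $m=m(p)$ such that every coloring of $[\{1,\dots,m\}]^{\leq n}$ with $p^{D(p+2)^n}$ colors admits a set of size $p+2$ on whose subsets the color depends only on the size. Put
\[Q=D(m+1)^n,\qquad W(p)=\max\{W_0(p),\ p^Q+m\}.\]

Let $T$ be a $W$-tree of height $a+1$ over $p$, and let $T_1<\dots<T_m$ be the last $m$ children of its root. At least $p^Q$ children precede them, so $b(T_i)\geq p^Q$ for each $i$. Given $t\subseteq T_1\cup\dots\cup T_m$ of size at most $n$, its \emph{trace} is the list of the indices $i$ such that $t$ meets $T_i$, together with the profiles of the corresponding sets $t\cap T_i$. There are at most $Q$ traces.

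\medskip
\emph{Thinning the children.} For $i=m,m-1,\dots,1$, we choose a subtree $T'_i$ of $T_i$, large over $b(T_i)$, such that:
\begin{itemize}
\item[$(*_i)$] for $u\subseteq\{0,\dots,b(T_i)\}$ and $t\subseteq T'_i\cup\dots\cup T'_m$ with $|u|+|t|\leq n$, the color $f(u\cup t)$ depends only on $u$ and the trace of $t$.
\end{itemize}
Suppose that $T'_{i+1},\dots,T'_m$ have been chosen. For each trace $\tau$ of a subset of their union, fix a subset $t_\tau$ with this trace. This includes the empty trace, which is the only one when $i=m$. For $v\subseteq\{0,\dots,\max T_i\}$ of size at most $n$, let
\[f_i(v)=\big(f(v\cup t_\tau)\big)_\tau,\]
with a fixed default color in the coordinates where $|v|+|t_\tau|>n$. The coloring $f_i$ has at most $p^Q\leq b(T_i)$ colors. Let $T'_i$ be given by the induction hypothesis for $f_i$ and the $W_0$-tree $T_i$ over $b(T_i)$.

To check $(*_i)$, consider two sets $s\cup t$ and $s'\cup t'$ with the same trace, where $s,s'\subseteq T'_i$, and $t,t'$ lie in the later subtrees and have trace $\tau$. Then
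\[f(u\cup s\cup t)=f(u\cup s\cup t_\tau)=f(u\cup s'\cup t_\tau)=f(u\cup s'\cup t').\]
The outer equalities follow from $(*_{i+1})$, because $b(T_{i+1})=\max T_i$, and are trivial if $i=m$. The middle one holds by the choice of $T'_i$, since $s$ and $s'$ are both empty or have the same profile. This recursion on $i$ involves only bounded searches, so it can be carried out in $M$. Looking at the coordinate of the empty trace, we also see that \eqref{eq:canon} holds at every node of every $T'_i$.

\medskip
\emph{Thinning the root.} Color each set of indices $\{i_1<\dots<i_r\}$, $r\leq n$, by the following table. For each $u\subseteq\{0,\dots,p\}$ of size at most $n$ and each list of $r$ profiles, the table gives the color $f(u\cup t)$ of the sets $t\subseteq T'_{i_1}\cup\dots\cup T'_{i_r}$ whose $r$ pieces are nonempty and have these profiles. We use a default color when there is no such $t$ with $|u|+|t|\leq n$. The table is well defined by $(*_1)$, and there are at most $p^{D(p+2)^n}$ tables. Choose $p+2$ indices on whose subsets the table depends only on $r$, and let $T'$ be the union of the corresponding $T'_i$.

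Bases have only decreased, so $T'$ is large and \eqref{eq:canon} still holds at the nodes below the root. Two subsets of $T'$ with the same profile move to a new child at the same positions, namely at the entries equal to $a+1$, and their corresponding pieces have the same profiles. Hence \eqref{eq:canon} holds at the root as well.
\end{proof}

Ramsey's theorem applied to the heights now turns profiles into shapes.

\begin{proposition}\label{prop:graded}
Let $T$ be a basic tree of nonstandard height over a nonstandard $p$, and let $f:[T]^n\to k$, with $n$ and $k$ standard. For every standard $a\geq1$, the set $T$ contains a basic tree $T'$ of height $a$ over $p$ such that $f$ is graded by $\lambda_{T'}$ on $T'$.
\end{proposition}
\begin{proof}
Let $h$ be a large standard number, and extend $f$ arbitrarily to the other sets of size at most $n$. By Lemmas~\ref{lem:widen} and~\ref{lem:canon}, $T$ contains a large tree $S$ of height $h$ over $p$ on which the color of an $n$-element set depends only on its profile.

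A profile is determined by its shape and its set of entries. Color each $L\subseteq\{1,\dots,h\}$ of size less than $n$ by the function which maps each shape with $|L|$ distinct values to the color of the profile with this shape and set of entries $L$. The number of colors depends only on $n$ and $k$. So if $h$ is large enough, there are heights $j_1<\dots<j_a$ on whose subsets this coloring depends only on $|L|$. Apply Lemma~\ref{lem:basic}(b) to $S$ and these heights.
\end{proof}

\section{Conservation}\label{sec:conservation}

\subsection{Conditions}

\begin{definition}
A \emph{condition} is a pair $(p,T)$, where $T$ is a basic tree over $p$ whose height is nonstandard and at most $p$. A condition $(p',T')$ \emph{extends} $(p,T)$ if $p'\geq p$ and $T'\subseteq T$ as sets. A cut $I$ is \emph{inside} $T$ if $T\cap I$ is unbounded in $I$ and $\max T\notin I$. In that case, a node $B$ of $T$ is \emph{open} if $\min B\in I$ and $\max B\notin I$.
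\end{definition}

We use overspill in the following form: if a $\Sigma_1$ property holds of all standard $a\geq1$, and $p$ is nonstandard, then it holds of some nonstandard $a\leq p$. Applying it to Proposition~\ref{prop:graded} gives:

\begin{lemma}\label{lem:ext-graded}
For every condition $(p,T)$ and every $f:[T]^n\to k$ with $n,k$ standard, there is an extension $(p,T')$ such that $f$ is graded by $\lambda_{T'}$ on $T'$.\qed
\end{lemma}

Any two open nodes are nested, and the smaller one has the larger or equal base. The next lemma shows that they approach the cut.

\begin{lemma}\label{lem:open}
Let $(p,T)$ be a condition and let $I$ be a semiregular cut inside $T$. For every $y\in I$, there is an open node $B$ with $b(B)\geq y$.
\end{lemma}
\begin{proof}
Let $a$ be the height of $T$. Then $a\leq p\in I$. Choose $x\in T\cap I$ with $x\geq y$. Consider the nodes which lie above $x$ and are children of a node containing $x$. They partition $\{z\in T:z>x\}$, and their bases are at least $x$. A node containing $x$ has base less than $x$, so there are at most $a(x+2)$ of these nodes. The set $E$ of their minima thus has its size in $I$.

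By semiregularity, $E\cap I$ is bounded in $I$, hence $M$-finite. It is nonempty, since it contains the element of $T$ following $x$. Let $B$ be the node whose minimum is $\max(E\cap I)$. If $\max B$ were in $I$, the next element of $T$ would be a larger member of $E\cap I$. So $B$ is open.
\end{proof}

\subsection{Arithmetical sets}\label{sec:arith}

Fix a standard arithmetical formula $\varphi(x)$, written with $\neg$, $\wedge$ and $\exists$, whose parameters are elements of $M$ and $M$-finite sets. For a subformula $\psi(\bar y)$ and a sequence of bounds $\bar c=(c_1,\dots,c_r)$, define the \emph{record} $v_\psi(\bar y;\bar c)$ by induction on $\psi$. For atomic $\psi$, it is the truth value of $\psi(\bar y)$ in $M$. Otherwise,
\begin{align*}
v_{\neg\chi}(\bar y;\bar c)&=v_\chi(\bar y;\bar c),\\
v_{\chi\wedge\chi'}(\bar y;\bar c)&=\big(v_\chi(\bar y;\bar c),\,v_{\chi'}(\bar y;\bar c)\big),\\
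v_{\exists u\chi}(\bar y;\bar c)&=\big(\{v_\chi(\bar y,u;\bar c):u\leq c_j\}\big)_{1\leq j\leq r}.
\end{align*}
Each $v_\psi$ is primitive recursive in its arguments and the parameters. For standard $r$, its values lie in a standard finite set which depends only on $\psi$ and $r$.

\begin{definition}
A basic tree $T$ of height $a$ is \emph{$\varphi$-uniform} if there is a function $\beta$ on its nodes of positive height, with $b(B)\leq\beta(B)<\min B$, satisfying the two properties below. For $z\in T$ and $1\leq r\leq a$, we write $\bar c^{\,r}(z)$ for $(\beta(B_1),\dots,\beta(B_r))$, where $B_j$ is the node of height $j$ containing $z$.
\begin{enumerate}[label=(U\arabic*)]
\item For every $r$, subformula $\psi$, node $B$ and tuple $\bar y\leq b(B)$, the record $v_\psi(\bar y;\bar c^{\,r}(z))$ is the same for all $z\in B$.
\item For every $r$, the record $v_\varphi(x;\bar c^{\,r}(z))$ is the same for all pairs $x<z$ in $T$ with $\lambda_T(x,z)>r$.
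\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:ext-uniform}
Every condition $(p,T)$ has an extension $(p,T')$ with $T'$ $\varphi$-uniform.
\end{lemma}
\begin{proof}
The existence of a $\varphi$-uniform basic tree $T'\subseteq T$ of height $a$ over $p$ is a $\Sigma_1$ property of $a$. By overspill, it suffices to prove it for standard $a\geq1$.

Let $n\geq2$ exceed the number of variables of $\varphi$, and let $h$ be a large standard number. Take $W$ from Lemma~\ref{lem:canon} for $n$ and $h$, and a $W$-tree $S\subseteq T$ of height $h$ over $p$ from Lemma~\ref{lem:widen}. For $z\in S$ and $L\subseteq\{1,\dots,h\}$, let $\bar c^{\,L}(z)$ list, by increasing height, the bases in $S$ of the nodes containing $z$ whose height is in $L$.

We define a coloring $f$. If $z\in S$ and $u\subseteq\{0,\dots,z-1\}$ has size less than $n$, then $f(u\cup\{z\})$ is the table of all records $v_\psi(\bar y;\bar c^{\,L}(z))$. Here $\psi$ ranges over the subformulas, $L$ over the subsets of $\{1,\dots,h\}$, and $\bar y$ over the tuples of elements of $u$, indexed by their positions in $u$. Other sets get a default color. The number of colors is standard, hence at most $p$.

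Let $S'$ be the large subtree of $S$ given by Lemma~\ref{lem:canon}. We apply \eqref{eq:canon} first with $s$ a singleton, and then with $s$ a pair and $u$ empty:
\begin{enumerate}[label=(\roman*)]
\item If $B$ is a node of $S'$ and $\bar y\leq b(B)$, then $v_\psi(\bar y;\bar c^{\,L}(z))$ is the same for all $z\in B$.
\item For $x<z$ in $S'$, the record $v_\varphi(x;\bar c^{\,L}(z))$ depends only on $L$ and on $j=\lambda_S(x,z)$. Call it $v(L,j)$.
\end{enumerate}
Color each set $L\cup\{j\}$ of size at most $a$, where $j$ is above all members of $L$, by $v(L,j)$. The number of colors depends only on $\varphi$ and $a$. So if $h$ is large enough, there are heights $j_1<\dots<j_a$ on whose subsets this color depends only on the size.

Let $T'$ be given by Lemma~\ref{lem:basic}(b) for $S'$ and these heights. A node of $T'$ of height $i\geq1$ is $B\cap T'$ for a unique node $B$ of $S$ of height $j_i$. Let $\beta(B\cap T')$ be the base of $B$ in $S$. It is at least the base of $B\cap T'$ in $T'$, and less than $\min(B\cap T')$. Then $\bar c^{\,r}(z)=\bar c^{\,\{j_1,\dots,j_r\}}(z)$. Property (U1) follows from (i), and (U2) follows from (ii) and the choice of the heights.
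\end{proof}

\begin{proposition}\label{prop:truth}
Let $(p,T)$ be a condition with $T$ $\varphi$-uniform. Let $I$ be a semiregular cut inside $T$ which contains the number parameters of $\varphi$, and interpret each set parameter $E$ by $E\cap I$. Then, in $(I,\Cod(M/I))$, the formula $\varphi(x)$ has the same truth value for all $x\in T\cap I$.
\end{proposition}
\begin{proof}
Fix an open node $B^*$, and let $r\geq1$ be its height. For a tuple $\bar y$ from $I$, define
\[v^r_\psi(\bar y)=v_\psi(\bar y;\bar c^{\,r}(z)),\]
where $z$ is any element of an open node of base at least $\bar y$. Such a node exists by Lemma~\ref{lem:open}. The value does not depend on these choices, by (U1) and because open nodes are nested.

We claim that if $v^r_\psi(\bar y)=v^r_\psi(\bar y')$, then $\psi(\bar y)$ and $\psi(\bar y')$ have the same truth value in $(I,\Cod(M/I))$. The proof is an external induction on $\psi$. Atomic formulas have the same truth value in this structure as in $M$, and the connectives are immediate.

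Let $\psi$ be $\exists u\chi$, and suppose that $\chi(\bar y,u)$ holds for some $u\in I$. By Lemma~\ref{lem:open}, there is an open node $B\subseteq B^*$ with $b(B)\geq u$. Let $j\leq r$ be its height. Then $u\leq\beta(B)$, and $\beta(B)\in I$ since $\beta(B)<\min B$. By the same lemma, there is an open node $C\subseteq B$ whose base is at least $\bar y$, $\bar y'$ and $\beta(B)$. Fix $z\in C$, and note that the $j$th entry of $\bar c^{\,r}(z)$ is $\beta(B)$. By hypothesis,
\[v_\psi(\bar y;\bar c^{\,r}(z))=v_\psi(\bar y';\bar c^{\,r}(z)).\]
Comparing the $j$th coordinates, we find $u'\leq\beta(B)$ such that
\[v_\chi(\bar y,u;\bar c^{\,r}(z))=v_\chi(\bar y',u';\bar c^{\,r}(z)).\]
All of $\bar y,\bar y',u,u'$ are at most $b(C)$, so this says that $v^r_\chi(\bar y,u)=v^r_\chi(\bar y',u')$. By induction, $\chi(\bar y',u')$ holds. The other direction is symmetric, and the claim is proved.

Now let $x,x'\in T\cap I$. Apply the claim to an open node $B^*$ of base at least $x$ and $x'$. For $z\in B^*$, both $\lambda_T(x,z)$ and $\lambda_T(x',z)$ exceed the height $r$ of $B^*$. By (U2), $v^r_\varphi(x)=v^r_\varphi(x')$. Hence $\varphi(x)$ and $\varphi(x')$ are equivalent.
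\end{proof}

\subsection{Building the cut}

\begin{proposition}\label{prop:cut}
Suppose that $M$ is countable, and let $(p_0,T_0)$ be a condition. There is a semiregular cut $I$ inside $T_0$ such that $(I,\Cod(M/I))\models\Tsf$.
\end{proposition}
\begin{proof}
We build, outside $M$, a sequence of conditions $(p_s,T_s)$ indexed by the standard integers, each extending the previous one. There are three kinds of tasks. There are countably many of them, and we treat each one infinitely often.

\begin{enumerate}
\item \emph{An $M$-finite set $E$.} If $|E|>p_s$, replace $E$ by the empty set at this stage. The root of $T_s$ has $p_s+2$ children, so some child $B$ other than the first satisfies $E\cap[\min B,\max B]=\emptyset$. Pass to the condition $(b(B),B)$.
\item \emph{An $M$-finite coloring $f:[\{0,\dots,\max T_0\}]^n\to k$, with $n,k$ standard.} Apply Lemma~\ref{lem:ext-graded}.
\item \emph{An arithmetical formula $\varphi(x)$ with parameters.} Apply Lemma~\ref{lem:ext-uniform}.
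\end{enumerate}

Let $I=\{y\in M:y\leq p_s\text{ for some }s\}$. At a stage of the first kind, $p_{s+1}$ belongs to $T_s$, so it exceeds $p_s$. Moreover $p_t<\max T_s$ for all $s$ and $t$. Hence $I$ is a cut inside every $T_s$. If $|E|\in I$, then $E$ is treated at some stage $s$ with $|E|\leq p_s$, and then $E\cap I$ is bounded by $\min T_{s+1}\in I$. So $I$ is semiregular, and $(I,\Cod(M/I))\models\WKL$ by Proposition~\ref{prop:kp}. Each $T_s\cap I$ is an infinite set of this structure.

Every coloring $[I]^n\to k$ of the structure is the restriction of a coloring considered in a task of the second kind. So it is graded on some $T_s\cap I$ by the restriction of $\lambda_{T_s}$. This restriction belongs to the structure, since its values are at most $p_s$. Thus $\GRT^n_k$ holds. The schemes $\Sub{\Sigma^0_m}$ hold by the tasks of the third kind and Proposition~\ref{prop:truth}.

Finally, consider an instance of $\FS^n$. It is the restriction of an $M$-finite function $f$ defined on $[\{0,\dots,\max T_0\}]^n$. Color $e=\{x_0<\dots<x_n\}$ by
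\[g(e)=\{i\leq n:f(e\setminus\{x_i\})=x_i\}.\]
For some $s$, the coloring $g$ is graded by $\lambda_{T_s}$ on $T_s$. Suppose that $i\in g(e)$ for some $e\in[T_s]^{n+1}$. By Lemma~\ref{lem:basic}(a), applied to a node of height $n+1$, there are elements
\[y_0<\dots<y_i<y'_i<y_{i+1}<\dots<y_n\]
of $T_s$ such that the gap between $y_i$ and $y'_i$ has height $1$, while the other gaps have heights at least $2$ and are ordered as the gaps of $e$. Removing either $y_i$ or $y'_i$ leaves a set with the shape of $e$. Hence $f(\{y_j:j\neq i\})$ equals both $y_i$ and $y'_i$, a contradiction. So $g$ is constantly empty on $T_s$, and $T_s\cap I$ is free for $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conservation}]
Suppose that $\RCA$ does not prove the sentence
\[\forall X\,\forall x\,\exists y\,\forall z\ \theta(X,x,y,z),\]
where $\theta$ is bounded. There is a countable model $(M,\mathcal S)$ of $\RCA$, with $M$ nonstandard, and there are $A\in\mathcal S$ and $c\in M$ such that $\forall y\,\exists z\,\neg\theta(A,c,y,z)$ holds. By $\Sigma^0_1$ bounding and primitive recursion, $\mathcal S$ contains an infinite set $Y$ such that
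\[(\forall y\leq x)(\exists z\leq x')\ \neg\theta(A,c,y,z)\quad\text{for all }x<x'\text{ in }Y.\]

For each standard $a$, the set $Y$ contains a basic tree of height $a$ over any given number. This follows by external induction on $a$, using $\Sigma^0_1$ induction to collect the children. Fix a nonstandard $p_0\geq c$. By overspill in $(M,\mathcal S)$, there is a condition $(p_0,T_0)$ with $T_0\subseteq Y$.

Let $I$ be given by Proposition~\ref{prop:cut}. Then $c\in I$, and $A\cap I\in\Cod(M/I)$ because $A\cap[0,\max T_0]$ is $M$-finite. For each $y\in I$, there are $x<x'$ in $T_0\cap I$ with $y\leq x$. So $\neg\theta(A,c,y,z)$ holds for some $z\in I$. Bounded formulas are absolute between the two structures. Hence $(I,\Cod(M/I))$ is a model of $\Tsf$ in which the sentence fails.

The last assertions of the theorem follow, since $\RCA$ is $\Pi^0_2$-conservative over $\PRA$~\cite[Section IX.3]{simpson} and does not prove the totality of the Ackermann function.
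\end{proof}

\section{Graded patterns and induction}\label{sec:induction}

\subsection{A grading with no avoidable shape}

In this subsection, we reason in $\RCA$ and assume that $\IS^0_2$ fails.

\begin{lemma}\label{lem:limsup}
There are a number $a$ and a function $g:\NN\to\{0,\dots,a\}$ such that, for every $j$, if $g(s)\geq j$ for unboundedly many $s$, then $g(s)>j$ for unboundedly many~$s$.
\end{lemma}
\begin{proof}
The schemes of $\Sigma^0_2$ and $\Pi^0_2$ induction are equivalent. So there are a formula $\theta(i)\equiv\forall x\exists y\,\theta_0(i,x,y)$, with $\theta_0$ bounded, and a number $a$, such that $\theta(0)$ holds, $\theta(i)$ implies $\theta(i+1)$ for all $i$, and $\theta(a)$ fails. Write $U(j)$ for $(\forall i\leq j)\,\theta(i)$. Then $U(0)$ holds, $U(j)$ implies $U(j+1)$, and $U(a)$ fails.

Let $\ell_j(s)$ be the greatest $x\leq s$ such that
\[(\forall i\leq j)(\forall x'<x)(\exists y<s)\ \theta_0(i,x',y).\]
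It is nondecreasing in $s$ and nonincreasing in $j$. By $\Sigma^0_1$ bounding, $\ell_j$ is unbounded if and only if $U(j)$ holds. Let $g(s)$ be the greatest $j\leq a$ such that $\ell_j(s+1)>\ell_j(s)$, or $0$ if there is none.

Suppose that $g(s)\geq j$ for unboundedly many $s$. We show that $U(j)$ holds. Otherwise $j\geq1$ and $\ell_j$ is bounded. The sum $\sum_{j\leq i\leq a}\ell_i(s)$ is then bounded and nondecreasing in $s$. By $\Sigma^0_1$ induction it is eventually constant, so $g(s)<j$ for all large $s$, a contradiction. Hence $j<a$ and $U(j+1)$ holds. Thus $\ell_{j+1}$ increases at unboundedly many $s$, and $g(s)>j$ at each of them.
\end{proof}

Fix such a function $g$, and define a grading of $\NN$ by
\[\lambda(x,y)=\max\{g(s):x\leq s<y\}.\]

\begin{proposition}\label{prop:unavoidable}
For every standard $t\geq2$, every infinite set contains $t$-element subsets of every shape with respect to $\lambda$.
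\end{proposition}
\begin{proof}
A \emph{copy of height $d$} is a tree $C$ of height $d$, in which every node of positive height has $t$ children, together with \emph{levels} $j_1<\dots<j_d\leq a$ such that $\lambda(x,y)=j_{\lambda_C(x,y)}$ on $C$. By Lemma~\ref{lem:basic}(a), a copy of height $t-1$ contains every shape of $t$-element sets. So it suffices to prove, by external induction on $d$, that every infinite set contains a copy of height $d$. For $d=0$, take any singleton. Assume the statement for $d$, and let $H$ be infinite.

We claim that for every $x$, there is a copy $C\subseteq H$ of height $d$, lying above $x$, all of whose levels are less than $\lambda(x,\min C)$. This is clear if $d=0$. Let $d\geq1$, and suppose that the claim fails for $x$. As $g$ is bounded, $\Sigma^0_1$ induction gives a maximum $j$ of $\{g(s):s\geq x\}$. Then $\lambda(x,y)=j$ for all large $y$. By the induction hypothesis, $H$ contains copies of height $d$ arbitrarily far out. By assumption, every such copy $C$ which is far enough has a level at least $j$. So $g(s)\geq j$ for some $s\geq\min C$. By Lemma~\ref{lem:limsup}, $g(s)>j$ for unboundedly many $s$. This contradicts the choice of $j$ and proves the claim.

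By the claim and $\Sigma^0_1$ induction, for every $R$ there are copies $C_1<\dots<C_R$ of height $d$ in $H$ such that, for $1<i\leq R$, all levels of $C_i$ are less than $\lambda(\max C_{i-1},\min C_i)$. There are at most $(a+1)^d$ possible lists of levels. Take $R$ large enough for the finite pigeonhole principle and the finite Ramsey theorem for pairs with $a+1$ colors. We obtain $t$ of these copies with the same levels, such that $\lambda(\max C_i,\min C_{i'})$ has the same value $j$ for any two of them with $i<i'$. Since
\[j\geq\lambda(\max C_{i'-1},\min C_{i'}),\]
the number $j$ exceeds their common levels. Hence $\lambda(x,y)=j$ whenever $x$ and $y$ lie in two different ones. Their union is a copy of height $d+1$.
\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
For (a), let $f:[\NN]^n\to k$. By $\GRT^n_k$, there is an infinite set $H$ on which $f$ is graded. The pattern induced by any subset of $H$ is graded by the restriction of the same grading. Since no member of $\W$ is graded, $H$ avoids them all.

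For (b), let $\pi:[m]^n\to k$ be a member of $\W$ graded by $\mu$. There is a function $\chi$ from shapes to $k$ such that $\pi(E)$ is the value of $\chi$ on the $\mu$-shape of $E$, for all $E\in[m]^n$. Suppose that $\IS^0_2$ fails, and let $\lambda$ be the grading of $\NN$ defined above. Let $f(s)$ be the value of $\chi$ on the $\lambda$-shape of $s$.

By Proposition~\ref{prop:unavoidable}, every infinite set contains elements $x_0<\dots<x_{m-1}$ whose $\lambda$-shape is the $\mu$-shape of $\{0,\dots,m-1\}$. (This is trivial if $m=1$.) The shape of a finite set determines the shapes of its subsets, since the gaps of a subset are maxima of consecutive gaps of the set. Hence $f(\{x_i:i\in E\})=\pi(E)$ for all $E\in[m]^n$. So no infinite set avoids $\pi$, and $\RT^n_k(\W)$ fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:thin}]
A graded coloring of $n$-element sets takes at most $F_{n-1}$ values. So if $\ell\geq F_{n-1}$, then $\GRT^n_k$ implies $\RT^n_{k,\ell}$, and Theorem~\ref{thm:conservation} applies.

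If $\ell<F_{n-1}$, choose a function $\chi$ from the shapes onto $\ell+1$ of the $k$ colors. If $\IS^0_2$ fails, color each $n$-element set by the value of $\chi$ on its $\lambda$-shape. By Proposition~\ref{prop:unavoidable}, this coloring takes $\ell+1$ values on every infinite set.
\end{proof}

\begin{remark}
Two restrictions in Theorem~\ref{thm:conservation} are necessary. First, $\forall\Pi^0_3$ cannot be replaced by $\forall\Pi^0_4$. Indeed, $\RT^2_2$ implies the pigeonhole principle for arbitrarily many colors, which is a $\forall\Pi^0_4$ sentence unprovable in $\RCA$ (Hirst~\cite{hirst}). Second, the number of colors must be standard, since $\forall k\,\RT^2_k$ implies $\BS^0_3$~\cite{cjs}.

We do not determine the full first-order part of the statements on either side of the dichotomy. In particular, we do not know whether $\RT^3_{3,2}$ has first-order consequences beyond $\IS_2$.
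\end{remark}

\end{document}
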